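# The capacity of oblivious deletions is $(1-p)/\mathrm{polylog}\frac{1}{1-p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guruswami and Li showed that binary codes of positive rate can correct any fraction $p<1$ of oblivious deletions. Their codes are non-explicit, and their rate is doubly exponentially small in $1/(1-p)^2$. We give explicit polynomial-time codes of rate $(1-p)/\log^{2+o(1)}\frac1{1-p}$. We also prove that no code has rate above $(1-p)/\log^{3/2-o(1)}\frac1{1-p}$. So for $p$ near $1$, oblivious deletions have strictly smaller capacity than random deletions. For every $p$ we give a minimax formula for the capacity and show that polynomial-time codes achieve it.

## 1. Introduction

Bits are written as $\pm1$ and logarithms are to base 2. Throughout, $p\in(0,1)$ and $q=1-p$. For a word $x$ and a set $S$ of positions, $x_S$ is the subsequence on $S$. The receiver sees $x_S$ but not $S$.

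A rate $R$ is *achievable against a fraction $p$ of oblivious deletions* if there are randomized encoders $\mathrm{Enc}:\{0,1\}^{\lceil Rn\rceil}\to\{\pm1\}^n$ and deterministic decoders $\mathrm{Dec}$ such that
$$\max_{\mu}\ \max_{S\subseteq[n],\ |S|\ge qn}\ \Pr[\mathrm{Dec}(\mathrm{Enc}(\mu)_S)\ne \mu]\to0\qquad(n\to\infty).$$
The encoder's randomness is private. Let $C(p)$ be the supremum of achievable rates. This is the model of Guruswami and Li [1]. Allowing fewer than $pn$ deletions makes no difference, since the decoder can truncate its input.

### Previous results

Guruswami and Li [1] proved non-constructively that $C(p)>0$ for every $p<1$. As $p\to1$, their proof gives
$$C(p)\ge 2^{-2^{\Theta(1/q^2)}}.$$
To my knowledge this has remained the best lower bound in that regime. The later work of Con and Li [2] treats a constant number of oblivious deletions. Positive-rate codes for adversarial deletions are known for $p<\sqrt2-1$ [3] and cannot exist for $p\ge1/2$.

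The known upper bounds come from the channel that deletes each bit independently with probability $p$. Soysal [4] bounds its capacity by $q/4$ for $p\ge0.65$. This approach cannot give $o(q)$, because that capacity is at least $q/9$ [5], and indeed at least $0.1221q$ [6].

Guruswami and Li asked whether explicit efficient codes exist. They also asked whether $C(p)$ matches the random-deletion capacity or is instead $o(1-p)$ [1, §7.2, Problems 3 and 4]. We answer both questions.

### New results

**Theorem 1.**

(a) For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for every $p\in(0,1)$,
$$C(p)\ \ge\ \frac{c_\varepsilon\, q}{\log^{2+\varepsilon}(2/q)}.$$
This rate is achieved by explicit codes with polynomial-time encoding and decoding.

(b) As $p\to1$,
$$C(p)=O\!\left(q\left(\frac{\log\log(1/q)}{\log(1/q)}\right)^{3/2}\right).$$

In the mutual information $I(X;X_S)$, the random word $X$ and the random set $S$ are always independent. Define
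$$F_\ell(q)=\min_{S:\ \mathbb E|S|\ge q\ell}\ \ \max_{X}\ I(X;X_S),$$
where the optimizations range over distributions of $S\subseteq[\ell]$ and $X\in\{\pm1\}^\ell$.

**Theorem 2.** For every $p\in(0,1)$ and $\ell\ge1$,
$$\frac{F_\ell(q)-\log(\ell+1)}{\ell}\ \le\ C(p)\ \le\ \frac{F_\ell(q)}{\ell}.$$
Every rate $R<C(p)$ is achieved by codes that can be constructed, encoded and decoded in time polynomial in $n$.

The algorithms use a finite table that depends on $p$ and $R$ but not on $n$. The degree of the polynomial also depends on $p$ and $R$. We do not determine the exact power of the logarithm in Theorem 1.

Theorem 1 follows from Theorem 2 and two finite statements.

**Proposition 3.** For every $\varepsilon>0$ and all large $K$, there is a random $X\in\{\pm1\}^{2^K}$ such that every random $S\subseteq[2^K]$ satisfies
$$I(X;X_S)\ge K^{-2-\varepsilon}\,\mathbb E|S|-1.$$

**Proposition 4.** For all large $L$, there is a random nonempty $S\subseteq[2^{4L}]$ of fixed size such that every $X$ satisfies
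$$I(X;X_S)=O\big(|S|\,(\log L/L)^{3/2}\big),$$
with an absolute implied constant.

*Proof of Theorem 1.* For (a), take $K=\lceil2\log(1/q)\rceil$ and $\ell=2^K$. For small $q$, Proposition 3 and Theorem 2 give
$$C(p)\ge qK^{-2-\varepsilon}-(K+2)q^2\ge\tfrac12qK^{-2-\varepsilon}.$$
The remaining $q$ are covered by monotonicity of $C$, after decreasing $c_\varepsilon$. Halving $c_\varepsilon$ makes the rate strictly less than $C(p)$, so Theorem 2 supplies efficient codes.

For (b), take $L=\lfloor\frac14\log(1/q)\rfloor$ and $\ell=2^{4L}\le1/q$. Use the set $S$ of Proposition 4 with probability $q\ell/|S|\le1$, and the empty set otherwise. The expected size is $q\ell$. Mutual information is convex in the channel, so $F_\ell(q)=O(q\ell(\log L/L)^{3/2})$. Now apply Theorem 2. ∎

### Ideas from earlier work

Codewords that oscillate at many scales are central to [1, 3]. Our upper bound uses an increment argument over scales, as in regularity lemmas for words [7, 8] and Drucker's density prediction [9].

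The minimax expression follows the theory of arbitrarily varying channels [10]. Paying $\log(\ell+1)$ bits for a block boundary is familiar from random deletions [11]. The idea of sending a short seed in place of shared randomness is due to Ahlswede [12]. Guruswami and Smith [13] hide such a seed at random positions.

**Notation.** A *block of height $t$* in $[2^K]$ is an interval $\{j2^t+1,\dots,(j+1)2^t\}$. The blocks form a binary tree with fewer than $2^{K+1}$ nodes. Other notation is local to each section. The three sections below are independent of one another.

## 2. The lower bound: proof of Proposition 3

We encode real numbers as the biases of blocks. A short vector of such numbers is called a packet. We first show that every set of about $K^{17\varepsilon}$ surviving positions can carry a packet, provided the encoder guesses correctly among $O(K\log K)$ layouts. A second guess, among at most $K+1$ heights, groups the packets so that $K$ of them share the $O(K)$-bit cost of specifying their location.

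It suffices to prove the proposition with exponent $2+18\varepsilon$, for $0<\varepsilon<1$. Fix integers
$$r=\lceil6/\varepsilon\rceil,\qquad \rho\ge(2r)^{2/\varepsilon}.$$
Implied constants in this section depend only on $\varepsilon$. Put $u=\lceil K^\varepsilon\rceil$ and $k=u^{17}$. Let $d$ be the least integer with $\rho^d>K$. Then $(2r)^d\le2rK^{\varepsilon/2}$, so for large $K$,
$$u\ge4r\rho(2r)^d.\tag{1}$$

A *layout* is a pair $(t,J)$ with $0\le t\le K$ and $J\subseteq\{0,\dots,t\}$, such that
$$J\subseteq\{t-j\rho^e:0\le j<\rho\}\quad\text{for some integer }0\le e<d.$$
The number $N_0$ of layouts is at most $(K+1)d2^\rho=O(K\log K)$.

### 2.1 Every set has a suitable layout

Let $T$ be a set of $k$ positions, listed in increasing order. Cut it into $u^5$ *short windows*, each consisting of $u^{12}$ consecutive elements. Also cut it into $u$ *long windows*, each consisting of $u^{16}$ consecutive elements. Windows of a word of length $k$ are defined in the same way.

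Call a block *heavy* if it contains at least $2u^{12}$ elements of $T$. Every heavy block contains a short window.

**Lemma 5.** For every such $T$ there are a layout $(t,J)$, a block $B$ of height $t$ with $T\not\subseteq B$, distinct heavy blocks $B_1,\dots,B_r\subseteq B$ with heights in $J$, and windows $Q_j\subseteq B_j$, such that one of the following holds.

(i) $|J|=1$ and all $Q_j$ are short.

(ii) All $Q_j$ are long, and $Q_j$ meets no heavy block that has height in $J$ and is properly contained in $B_j$.

*Proof.* For $i\in T$, let $\eta(i)$ be the least height of a heavy block containing $i$. For a block $B$ of height $t$ and $0\le e\le d$, put
$$\Gamma(B,e)=\{i\in T\cap B:\ t-\rho^e<\eta(i)\le t\},\qquad m_e=\tfrac k2(2r)^{e-d}.$$
By (1), $m_0\ge2r\rho u^{16}$.

Take the smallest block containing $T$, and let $B^*$ be a child of it holding at least $k/2$ elements of $T$. Then $B^*$ is heavy and $T\not\subseteq B^*$. Also $\Gamma(B^*,d)=T\cap B^*$ has size at least $m_d$.

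Choose the least $e\ge0$ for which some block $B\subseteq B^*$ has $|\Gamma(B,e)|\ge m_e$. Fix this $B$, and let $t$ be its height. All elements of $\Gamma(B,0)$ lie in non-heavy children of $B$, so $|\Gamma(B,0)|<4u^{12}\le m_0$. Hence $e\ge1$. Let
$$J=\{t-j\rho^{e-1}:0\le j<\rho\}\cap\{0,\dots,t\}.$$

If $B$ contains $r$ heavy blocks of a single height $t'\in J$, then (i) holds with the layout $(t,\{t'\})$.

Otherwise, $B$ contains fewer than $r$ heavy blocks at each height in $J$, and thus fewer than $r\rho$ in total. As $B'$ ranges over these blocks, the sets $\Gamma(B',e-1)$ cover $\Gamma(B,e)$. By minimality of $e$, each has size less than $m_e/(2r)$. Those of size less than $m_e/(2r\rho)$ cover fewer than $m_e/2$ elements together. So there are $r$ of these blocks, $B_1,\dots,B_r$, with
$$|\Gamma(B_j,e-1)|\ge\frac{m_e}{2r\rho}\ge\frac{m_0}{\rho}\ge2ru^{16}.$$

From $T\cap B_j$, remove the heavy blocks at the next lower height in $J$, if there is such a height. This removes every heavy proper sub-block of $B_j$ with height in $J$, and it removes no element of $\Gamma(B_j,e-1)$. Fewer than $r$ intervals were removed, so what remains consists of at most $r$ runs of consecutive elements of $T$. One run has at least $2u^{16}$ elements and therefore contains a long window $Q_j$. This gives (ii). ∎

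### 2.2 Sending one packet

A *packet* is a vector $a\in[0,1]^r$. To *write $a$* in a block $B$ of height $t$ using the layout $(t,J)$, do the following.

1. Give each sub-block of $B$ with height in $J$ an independent uniform label from $\{-r,\dots,r\}$. This includes $B$ itself if $t\in J$.
2. For each position $i\in B$, find the smallest block containing $i$ that has a nonzero label. If that label is $\pm j$, give $X_i$ mean $\pm a_j$. If there is no such block, give $X_i$ mean $0$.
3. Draw the symbols $X_i$ independently given the labels.

**Lemma 6.** For large $K$, there are sets $\mathcal L(y)\subseteq[0,1]^r$, indexed by $y\in\{\pm1\}^k$ and each of volume at most $K^{-5}$, with the following property. Let $T$, $(t,J)$ and $B$ be as in Lemma 5, and write any packet $a$ in $B$ using $(t,J)$. Then, whatever the symbols outside $B$ are,
$$\Pr[a\in\mathcal L(X_T)]\ge c_0:=\tfrac12(2r+1)^{-r}.$$

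*Proof.* For $\nu\in\{u^5,u\}$, consider the partition of $y$ into $\nu$ windows. Write $\bar y_Q$ for the average of $y$ on a window $Q$. Let $A_\nu(y)$ be the set of $z\in[0,1]$ such that
$$\big|(2r+1)^{-h}z-\bar y_Q\big|\le\frac{2\sqrt r}{u\nu}$$
for one of these $\nu$ windows $Q$ and some integer $0\le h<\rho$. This set has measure $O(1/u)$. Define
$$\mathcal L(y)=A_{u^5}(y)^r\cup A_u(y)^r.$$
Its volume is $O(u^{-r})=O(K^{-6})$.

With probability $(2r+1)^{-r}$, each $B_j$ receives the label $+j$. Condition on this event. Let $h_j<\rho$ be the number of heights in $J$ below that of $B_j$.

A position $i\in Q_j$ lies in exactly $h_j$ labelled proper sub-blocks of $B_j$. None of them is heavy, so their labels are unaffected by the conditioning. If all these labels are zero, $X_i$ has mean $a_j$. Otherwise it has mean zero, by the sign symmetry of the labels. Hence
$$\mathbb E X_i=(2r+1)^{-h_j}a_j.$$

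In case (i), the symbols on $Q_j$ are independent, so their average has variance at most $u^{-12}$.

In case (ii), group the positions of $Q_j$ by their blocks at the next lower height in $J$, or into singletons if $h_j=0$. Different groups are independent, and each has fewer than $2u^{12}$ elements. So the average has variance at most $2u^{12}/u^{16}$.

In both cases the variance is at most $2/(u\nu)^2$, where $\nu$ is the number of windows of the relevant kind. By Chebyshev's inequality, each average is within $2\sqrt r/(u\nu)$ of its mean except with probability at most $1/(2r)$. With conditional probability at least $1/2$ this holds for every $j$, and then $a\in A_\nu(X_T)^r$. ∎

### 2.3 The input distribution

For every block $D$ and every $i\in[K]$, draw an independent uniform packet $a(D,i)$. Let $U$ denote this whole collection.

Independently choose a uniform layout $\Lambda=(t,J)$, and then a uniform height $s\in\{t,\dots,K\}$. For each block $B$ of height $t$, independently choose a uniform index $\iota(B)\in[K]$. Write the packet $a(D,\iota(B))$ in $B$ using $\Lambda$, where $D$ is the block of height $s$ containing $B$. This defines $X$.

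Put $Y=X_S$. By data processing, $I(X;Y)\ge I(U;Y)$. We bound the latter using a test function.

Cut a word $y$ into $M=\lfloor|y|/k\rfloor$ consecutive pieces $y^{(1)},\dots,y^{(M)}$ of length $k$, discarding the remainder. A *certificate* is a sequence
$$(j_1,D_1,i_1),\dots,(j_w,D_w,i_w),\qquad w\ge0,$$
where $1\le j_1<\dots<j_w\le M$, the $D_\alpha$ are blocks, $i_\alpha\in[K]$, and the pairs $(D_\alpha,i_\alpha)$ are distinct.

Its *weight* is $K^w2^{-(K+1)v}$, where $v$ is the number of maximal constant runs in $D_1,\dots,D_w$. It is *valid* if $a(D_\alpha,i_\alpha)\in\mathcal L(y^{(j_\alpha)})$ for every $\alpha$. Let $Z(U,y)\ge1$ be the total weight of valid certificates, and let $\bar Z(y)=\mathbb E_U Z(U,y)$.

For fixed $y$, a certificate of length $w$ is valid with probability at most $K^{-5w}$. Each $i_\alpha$ has $K$ choices. Summing over $D_\alpha$ contributes a factor at most $2$: repeating the previous block contributes $1$, and each of the fewer than $2^{K+1}$ other blocks contributes $2^{-(K+1)}$. Thus
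$$\bar Z(y)\le\sum_w\binom Mw(K\cdot K\cdot2\cdot K^{-5})^w=(1+2K^{-3})^M.$$

For each $y$, the function $Z(\cdot,y)/\bar Z(y)$ is a probability density with respect to the law of $U$. Nonnegativity of relative entropy therefore gives
$$I(U;Y)\ge\mathbb E\log\frac{Z(U,Y)}{\bar Z(Y)}\ge\mathbb E\log Z(U,Y)-\frac{3\,\mathbb EM}{K^3}.\tag{2}$$

**Lemma 7.** For large $K$ and every fixed $S$, with $M=\lfloor|S|/k\rfloor$,
$$\mathbb E\log Z(U,X_S)\ge\frac{M}{4KN_0}-\frac12.$$

*Proof.* Cut $S$ into consecutive pieces $T_1,\dots,T_M$ of size $k$, discarding the remainder. Lemma 5 assigns to each piece a layout and a block that meets the piece but does not contain it. An interval meeting three pieces contains the middle one, so each block is assigned at most twice.

Let $\mathcal B_\Lambda$ be the set of blocks assigned together with the layout $\Lambda$. For each $B\in\mathcal B_\Lambda$, fix one piece $T_{j(B)}$ that was assigned $(\Lambda,B)$. We have
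$$\sum_\Lambda|\mathcal B_\Lambda|\ge M/2.$$
The members of $\mathcal B_\Lambda$ have equal height and correspond to distinct pieces. Since $B$ meets $T_{j(B)}$, the index $j(B)$ is strictly increasing from left to right.

Given $\Lambda$, call a block *rich* if it contains at least $K$ members of $\mathcal B_\Lambda$. If $|\mathcal B_\Lambda|\ge K$, the root is rich, and every member lies in a non-rich child of a rich block. Each such child holds fewer than $K$ members. So in all cases the number of rich blocks is at least $|\mathcal B_\Lambda|/(2K)-1/2$.

Let $V$ be the number of rich blocks of height $s$. Each rich block has height $s$ with probability at least $1/(K+1)$. Therefore
$$(K+1)\,\mathbb EV\ge\frac{M}{4KN_0}-\frac12.\tag{3}$$

Now fix $\Lambda$ and $s$. In each rich block $D$ of height $s$, select the first $K$ members of $\mathcal B_\Lambda$. Call a selected member $B$ *good* if both of the following hold:

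- No other selected member in $D$ has the index $\iota(B)$.
- The packet $a(D,\iota(B))$ lies in $\mathcal L(X_{T_{j(B)}})$.

The first event has probability $(1-1/K)^{K-1}\ge1/3$. Given $U$ and all the indices, the second has probability at least $c_0$, by Lemma 6.

The triples $(j(B),D,\iota(B))$ of the good members, listed from left to right, form a valid certificate with $v\le V$. Hence, for large $K$,
$$\mathbb E[\log Z\mid\Lambda,s]\ge V\Big(\frac{c_0}{3}K\log K-(K+1)\Big)\ge(K+1)V.$$
The lemma follows from (3). ∎

Average Lemma 7 over $S$ and substitute into (2). Since $N_0=O(K\log K)$ and $k=O(K^{17\varepsilon})$, for large $K$ we obtain
$$I(X;X_S)\ge\frac{\mathbb EM}{8KN_0}-\frac12\ge\frac{\mathbb E|S|}{8kKN_0}-1\ge K^{-2-18\varepsilon}\,\mathbb E|S|-1.$$
This proves Proposition 3. ∎

## 3. The upper bound: proof of Proposition 4

The channel keeps small clusters of positions. The spacing within a cluster and the spacing between clusters are both chosen at random scales.

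We use the following telescoping bound. If $\psi$ is nondecreasing and increases by at most $A$ on the integers from $b$ to $b+L-1+t$, then
$$\frac1L\sum_{s=b}^{b+L-1}\big(\psi(s+t)-\psi(s)\big)\le\frac{tA}{L}.\tag{4}$$
Indeed, each unit increment is counted at most $t$ times.

We also need a version of the method of types.

**Lemma 8.** Let $(A_i,B_i)$, $i\in[m]$, be random pairs with values in a fixed set of size $M$. Let $X$ be any finite random variable, and let $\iota\in[m]$ be uniform and independent of everything else. Then
$$H(A_1,\dots,A_m\mid B_1,\dots,B_m)\le M\log(m+1)+mH(A_\iota\mid B_\iota,X).$$

*Proof.* Let $\pi$ be the empirical distribution of the pairs. It takes at most $(m+1)^M$ values. The left side is at most
$$H(\pi)+\sum_iH(A_i\mid B_i,\pi)\le M\log(m+1)+mH(A_\iota\mid B_\iota,\pi).$$
Given $(\pi,X)$, the pair $(A_\iota,B_\iota)$ has law $\pi$. Hence
$$H(A_\iota\mid B_\iota,\pi)=H(A_\iota\mid B_\iota,\pi,X)\le H(A_\iota\mid B_\iota,X).\qquad∎$$

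### 3.1 The random set

Let $k=2^\kappa$ be the power of two with $\sqrt{L\log L}\le k<2\sqrt{L\log L}$. A *probe* of a block $D$ of height at least $2L$ is the following random set of $k$ positions.

1. Choose $a\in\{0,\dots,L-1\}$ uniformly.
2. Choose a uniform block $B\subseteq D$ of height $a+\kappa$.
3. Independently choose one uniform position in each of the $k$ height-$a$ sub-blocks of $B$.

Probing $D$ is equivalent to choosing a uniform sub-block of any fixed height at least $2L$ and probing that sub-block.

To form $S$, choose $s\in\{2L,\dots,3L-1\}$ uniformly, and then a uniform block $G$ of height $s+L$. Independently probe each of the $N=2^L$ height-$s$ sub-blocks of $G$. Let $S$ be the union of these probes, so $|S|=kN$.

### 3.2 One probe

Fix any distribution of $X$, and consider an auxiliary experiment. Choose a uniform position independently of $X$, and let $D_j$ be the block of height $j$ containing it. Let $Z\in\{\pm1\}^k$ be the word read from $X$ by a fresh probe of $D_{2L}$. Let $W$ be its *weight*, the number of $+1$ symbols.

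For $2L\le j\le4L$, given $X$ and $D_j$, the word $Z$ is distributed as the output of a probe of $D_j$. For these $j$, put
$$f(j)=H(W\mid X,D_j),\qquad g(j)=H(Z\mid W,X,D_j).$$
Both functions are nondecreasing, because $D_j$ determines $D_{j+1}$. Clearly $0\le f\le\log(k+1)$.

**Lemma 9.** $g(4L)-g(2L)\le k\kappa/L$.

*Proof.* Let $a$ and $B$ be the choices made by the probe. Since $B$ determines $D_{2L}$,
$$g(4L)-g(2L)\le\mathbb E\log\binom kW-H(Z\mid W,X,a,B).\tag{5}$$

Fix $X$, $a$ and $B$. The symbols of $Z$ are then independent. Their probabilities $\theta_1,\dots,\theta_k$ of being $+1$ are the densities of $+1$ in the height-$a$ sub-blocks of $B$. Let $\theta$ be the mean of the $\theta_i$, which is the density in $B$.

Let $Q$ be the i.i.d. law with parameter $\theta$. Under $Q$, a word is uniform given its weight. So the chain rule for relative entropy gives, for these fixed $X,a,B$,
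$$\mathbb E\log\binom kW-H(Z\mid W)\le D_{\rm KL}(\mathrm{law}(Z)\,\|\,Q)=kh_2(\theta)-\sum_ih_2(\theta_i),$$
where $h_2$ is binary entropy.

Let $\psi(j)$ be the expectation of $h_2$ of the density of $+1$ in $X$ on $D_j$. Then $0\le\psi\le1$, and $\psi$ is nondecreasing by concavity. Averaging the last display bounds the right side of (5) by $k\,\mathbb E_a[\psi(a+\kappa)-\psi(a)]$. By (4), this is at most $k\kappa/L$. ∎

### 3.3 All the probes

Write $Y=X_S=Z_1\cdots Z_N$, where $Z_i$ is the output of the $i$th probe from the left. Let $W_i$ be the weight of $Z_i$. Since $(s,G)$ is independent of $X$,
$$I(X;Y)\le I(X;Y\mid s,G)=H(Y\mid s,G)-H(Y\mid X,s,G).$$

Given $(X,s,G)$, the probes are independent. Also, given $s$, a uniform height-$s$ sub-block of $G$ is a uniform block of height $s$. Therefore
$$H(Y\mid X,s,G)=N\,\mathbb E_s[f(s)+g(s)].\tag{6}$$

Fix $(s,G)$ and an integer $0\le t\le L$. Group the probes by the blocks of height $s+t$ containing them. Each group has $2^t$ probes. Given $X$, a uniform member of the group in a block $D$ is distributed as a probe of $D$.

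Apply Lemma 8 to each group in two ways. First apply it to the weights, with trivial $B_i$ and $M=k+1$. Then apply it to the pairs $(Z_i,W_i)$, which take $M=2^k$ values. Summing over groups and averaging over $(s,G)$ gives
$$\frac1NH(W_1,\dots,W_N\mid s,G)\le\mathbb E_sf(s+t)+(k+1)(t+1)2^{-t},\tag{7}$$
$$\frac1NH(Y\mid W_1,\dots,W_N,s,G)\le\mathbb E_sg(s+t)+2^k(t+1)2^{-t}.\tag{8}$$

Use $t=t_1=\lceil3\log L\rceil$ in (7) and $t=t_2=2k$ in (8). For large $L$, both are at most $L$, and both error terms are $O(L^{-2})$. Add (7) and (8), and subtract (6) divided by $N$. By (4) and Lemma 9,
$$\frac{I(X;Y)}N\le\frac{t_1\log(k+1)}L+\frac{t_2}L\cdot\frac{k\kappa}L+O(L^{-2})=O\!\left(\frac{\log^2L}{L}\right).$$
Since $|S|=kN$ and $k\ge\sqrt{L\log L}$, Proposition 4 follows. ∎

## 4. The coding theorem: proof of Theorem 2

Fix $\ell$ and write $F=F_\ell(q)$.

### 4.1 Converse

Take a distribution attaining the minimum in the definition of $F$. With probability $\delta>0$, replace its sample by all of $[\ell]$. The resulting set has mean size at least $(q+\delta p)\ell$. By convexity, its channel has Shannon capacity at most $F+\delta\ell$.

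Apply this channel independently to $\lfloor n/\ell\rfloor$ consecutive intervals of length $\ell$, and delete the remaining positions. With probability $1-o(1)$, at least $qn$ positions survive. So a code for oblivious deletions has vanishing error on this channel.

The received word is a function of the outputs of $\lfloor n/\ell\rfloor$ uses of a memoryless channel. Fano's inequality bounds the rate by $F/\ell+\delta$. Letting $\delta\to0$ gives $C(p)\le F/\ell$.

It remains to construct efficient codes of every positive rate
$$R<\frac{F-\log(\ell+1)}\ell.\tag{9}$$
By the converse, every $R<C(p)$ satisfies (9) for large $\ell$. So this construction proves the whole theorem.

### 4.2 A score function

**Lemma 10.** For every $\delta>0$, there are a distribution $P$ on $\{\pm1\}^\ell$ and a real function $\phi(x,y)$, defined for $|x|=\ell$ and $|y|\le\ell$, such that for $X\sim P$:

(a) $\mathbb E\,2^{\phi(X,y)}=1$ for every fixed $y$;

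(b) $\mathbb E\,\phi(X,X_S)\ge F-\delta$ for every random $S$ with $\mathbb E|S|\ge q\ell$.

The values of $P$ can be taken to be dyadic rationals, and those of $2^\phi$ to be rational.

*Proof.* Consider strictly positive distributions $P(x)$ and strictly positive conditional distributions $V(x\mid y)$. For a distribution $\sigma$ of $S$, define
$$\Phi(P,V;\sigma)=\sum_{S,x}\sigma(S)P(x)\log\frac{V(x\mid x_S)}{P(x)}.$$
Its supremum over $V$ is $I(X;X_S)$, approached by the posterior distribution.

The function $\Phi$ is continuous and linear in $\sigma$. It is jointly concave in $(P,V)$, because $(a,b)\mapsto a\log(b/a)$ is concave. Sion's minimax theorem [14] allows the supremum and minimum of a continuous concave–convex function on convex sets to be exchanged when the minimizing set is compact. The admissible $\sigma$ form a compact convex set, so
$$\sup_{P,V}\min_\sigma\Phi=\min_\sigma\sup_{P,V}\Phi=F.$$
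Choose $(P,V)$ within $\delta/2$ of the supremum. Perturb it slightly so that $P$ is dyadic and $V$ is rational. Then take $\phi(x,y)=\log(V(x\mid y)/P(x))$. ∎

### 4.3 The encoder

By (9), we can choose positive rationals $\beta$, $\theta$ and $\delta<1$ such that
$$R\ell<(1-\delta)\beta,\qquad \beta+\log(\ell+1)+\delta<\theta<F-3\delta.\tag{10}$$
Take $P$ and $\phi$ from Lemma 10. Fix an integer $g\ge\max\{1/\beta,\ 4\|\phi\|_\infty^2/\delta^3\}$. None of these objects depends on $n$. Set
$$m=\lceil(5/\delta)\log n\rceil,\qquad N=\lfloor n/(gm\ell)\rfloor,\qquad b=\lfloor\beta gm\rfloor.$$
Divide the first $Ngm\ell$ positions into $gN$ *slots*. Each slot consists of $m$ consecutive *cells* of length $\ell$.

**Outer code.** Use a Reed–Solomon code over $\mathbb F_{2^b}$ of length $N\le2^b$ and dimension $\lfloor(1-\delta)N\rfloor$. It carries $((1-\delta)\beta/\ell-o(1))n$ bits, which exceeds $Rn$ for large $n$. Let $c_1,\dots,c_N$ be the encoding of the message.

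**Inner words.** We assign to every pair $(j,c)\in[N]\times\mathbb F_{2^b}$ a word $x(j,c)$ with law $P^{\otimes gm}$, so that these words are $(gm\ell+1)$-wise independent.

To do this, evaluate a uniformly random polynomial of degree at most $gm\ell$ over a binary field of size $n^{O(1)}$. Take the field large enough that each pair has its own evaluation point, and that each value supplies enough fair bits for $gm$ samples from $P$. The polynomial is specified by a *seed* $z\in\{0,1\}^h$, where $h=O(\log^2n)$.

**Transmission.** The encoder draws $z$ privately. It then performs two steps with fresh randomness.

1. Split each $x(j,c_j)$ into $g$ fragments of $m$ cells. Assign the $gN$ fragments to the slots by a uniform bijection. Multiply each slot by an independent uniform sign. Fill the $O(\log n)$ leftover positions with independent uniform bits.

2. Divide $[n]$ into *stretches* of length $\lceil\sqrt n\rceil$, the last possibly shorter. Overwrite each stretch independently with probability $\gamma=1/\lceil\log n\rceil$. To overwrite a stretch, choose a uniform $i\in[h]$ and fill the stretch with independent bits of mean $(2i+z_i)\Delta$, where $\Delta=1/\lceil n^{1/10}\rceil$.

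Fix a message and a set $S$ with $|S|\ge qn$, and let $y$ be the received word. All estimates below are uniform in the message and in $S$.

### 4.4 Recovering the seed

The decoder cuts $y$ into consecutive windows of length $w=\lceil n^{1/4}\rceil$, discarding the remainder. It rounds the average of each window to the nearest multiple of $\Delta$.

**Claim.** With probability $1-o(1)$, the nonzero values occurring in more than $\sqrt n$ windows are exactly $(2i+z_i)\Delta$ for $i\in[h]$. These values determine $z$.

*Proof.* Call a window *pure* if it comes from a single stretch. Purity depends only on $S$. At most $\sqrt n$ windows are impure, and $\Omega(n^{3/4})$ are pure.

A pure window from an overwritten stretch consists of independent bits of mean $(2i+z_i)\Delta$, given $i$ and $z$.

For any other pure window, condition on everything except the slot signs and the leftover bits. The sum of the window then has the form $\sum_\alpha\xi_\alpha a_\alpha$, where the $\xi_\alpha$ are independent uniform signs. Here $|a_\alpha|\le m\ell$ and $\sum|a_\alpha|\le w$, so $\sum a_\alpha^2\le wm\ell$.

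By Hoeffding's inequality, a pure window rounds to its intended value, $(2i+z_i)\Delta$ or $0$ respectively, except with probability at most
$$2\exp\big(-w\Delta^2/(8m\ell)\big)=\exp\big(-\Omega(n^{1/20}/\log n)\big).$$
So with probability $1-o(1)$, all pure windows round correctly. In that case no wrong nonzero value occurs more than $\sqrt n$ times.

For fixed $i$, count the pure windows in stretches overwritten with index $i$. This count is a sum of independent terms, one per stretch, each between $0$ and $O(n^{1/4})$. Its mean is $\Omega(n^{3/4}/\log^3n)$. By Chebyshev's inequality, it exceeds $\sqrt n$ except with probability $O(n^{-1/2}\log^3n)$. A union bound over $i\in[h]$ finishes the proof. ∎

It now suffices to analyse the rest of the decoder when it is run with the true seed.

### 4.5 Recovering the message

An *alignment* specifies, for each of $g$ fragments, a sign, a starting offset in $y$, and $m$ lengths in $\{0,\dots,\ell\}$. For each fragment, read $m$ consecutive substrings of $y$ with these lengths from that offset, and multiply them by the sign. The substrings are required to fit inside $y$.

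This produces words $y_1,\dots,y_{gm}$. The set of alignments depends only on $|y|=|S|$, and its size is at most $(2n+2)^g(\ell+1)^{gm}$.

Write $x(j,c)_i$ for the $i$th cell of $x(j,c)$. The decoder *accepts* $(j,c)$ if some alignment satisfies
$$\sum_{i=1}^{gm}\phi\big(x(j,c)_i,\,y_i\big)\ge\theta gm.\tag{11}$$
It then interpolates the Reed–Solomon codeword from the accepted pairs.

**No false pair is accepted.** Fix a pair $(j,c)$ with $c\ne c_j$, and fix an alignment. Condition on the bijection, the signs, the leftover bits, and the choice of overwritten stretches and their indices. All of these are independent of the seed. The alignment reads a fixed set of at most $gm\ell$ transmitted positions.

First suppose that the overwritten bits were independent and uniform. The symbols read would then depend on the seed only through at most $gm\ell$ of the words $x(j',c_{j'})$. They would therefore be independent of $x(j,c)$. By Lemma 10(a) and Markov's inequality, (11) would have probability at most $2^{-\theta gm}$.

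For every seed, the actual law of the overwritten bits that are read has density at most
$$\big(1+(2h+1)\Delta\big)^{gm\ell}\le2$$
with respect to the uniform law, for large $n$. So the actual probability of (11) is at most $2\cdot2^{-\theta gm}$.

By a union bound and (10), the probability that any false pair is accepted is at most
$$2N2^b(2n+2)^g(\ell+1)^{gm}2^{-\theta gm}\le2n(2n+2)^gn^{-5g}=o(1).$$

**Enough true pairs are accepted.** First ignore the overwriting step. Let $E_j$ be the event that the true alignment of $x(j,c_j)$ fails (11).

Suppose temporarily that the slots of its fragments are chosen independently and uniformly. The $g$ fragment scores, each divided by $m$, are then i.i.d. and bounded in absolute value by $\|\phi\|_\infty$. Their mean is $\mathbb E\phi(X,X_{S'})$, where $X\sim P$ and $S'\subseteq[\ell]$ is the pattern of $S$ in a uniformly chosen cell.

Only $O(\log n)$ positions lie outside the cells, so $\mathbb E|S'|\ge q\ell-o(1)$. Replacing $S'$ by $[\ell]$ with probability $o(1)$ makes it admissible in Lemma 10(b). So the mean is at least $F-\delta-o(1)>\theta+\delta$. Chebyshev's inequality gives
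$$\Pr[E_j]\le\frac{\|\phi\|_\infty^2}{g\delta^2}\le\frac\delta4.$$
In this temporary experiment, $E_j$ and $E_{j'}$ are independent for $j\ne j'$, because their inner words are independent.

In the actual encoder, the $2g$ slots of two inner words are sampled without replacement. This changes their joint law by $O(1/N)$ in total variation. So the fraction of $j$ for which $E_j$ occurs has mean at most $\delta/4+o(1)$ and variance $O(1/N)$. With probability $1-o(1)$, it is at most $\delta/2$.

Now restore the overwriting step. Each slot meets at most two stretches, so an inner word is touched with probability at most $2g\gamma=o(1)$. By Markov's inequality, at most $\delta N/2$ inner words are touched, with probability $1-o(1)$.

Hence, with probability $1-o(1)$, the decoder accepts at least $(1-\delta)N$ true pairs and no false pair. Interpolation then recovers the message.

**Running time.** The quantities $g$ and $\ell$ are constants, and $m,b=O(\log n)$. There are therefore polynomially many pairs and alignments. Each test (11) reduces to comparing rational numbers, since $2^\phi$ and $\theta$ are rational. The fields have polynomial size and can be constructed by exhaustive search. The encoder's random choices can be sampled from fair bits in polynomial time, with total variation error $o(1)$. This completes the proof of Theorem 2. ∎
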